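\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Weinstein domains as branched covers of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loi and Piergallini proved that every 4-dimensional Stein domain is a simple 3-fold branched cover of the 4-ball. We extend their theorem to higher dimensions. Up to deformation, every Weinstein domain of dimension $2n$ is a finite holomorphic cover of the round ball in $\C^n$. When the tangent bundle is trivial, the cover can be taken to be simple and of degree $n+4$, however complicated the domain is. This is within three of the best possible bound, and no bound polynomial in $n$ holds for general tangent bundles. Every contractible Weinstein domain, in any dimension at least six, is a simple 6-fold cover of the standard ball.
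\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Branched covers have been used to describe manifolds since the work of Alexander \cite{Al}. Such a description is most useful when the number of sheets is fixed, so that all the complexity of the manifold is carried by the branch locus. Hilden \cite{Hi} and Montesinos \cite{Mo1} showed that three sheets suffice for closed orientable 3-manifolds, and Giroux \cite{Gi} showed the same for contact 3-manifolds. Loi and Piergallini \cite{LP} proved that every compact Stein surface is a simple 3-fold cover of $B^4$ branched along a complex curve.

In this paper we prove a version of the Loi--Piergallini theorem in all higher dimensions. By a \emph{cover of the ball} we mean the preimage of a round ball in $\C^n$ under a finite holomorphic map from a complex $n$-manifold. A cover has a natural Weinstein structure (Sec.~\ref{sec:covers}).

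\begin{theorem}\label{thm:main}
Let $W$ be a connected Weinstein domain of dimension $2n\ge 6$ whose tangent bundle is trivial as a complex vector bundle. Then $W$ is deformation equivalent to a simple cover of the ball of degree $n+4$. Near each ramification point, the covering map has the form $(w,z_2,\dots,z_n)\mapsto(w^2,z_2,\dots,z_n)$.
\end{theorem}

The hypothesis holds for smooth affine complete intersections and for cotangent bundles of stably parallelizable manifolds. It allows any finitely presented fundamental group and any number of handles. The theorem recovers the Weinstein structure, and not only the smooth manifold.

\subsection{Scientific context}
The work of Loi and Piergallini describes Stein surfaces in two ways, as Lefschetz fibrations (see also \cite{AO}) and as branched covers. Aranda, Cahn, Roy and Zhang \cite[Sec.~7]{ACRZ} recently used the second description to encode Weinstein 4-manifolds by diagrams labeled with transpositions. Their paper was the starting point for ours.

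Giroux and Pardon \cite{GP} extended the first description to all dimensions. In dimension four one passes from fibrations to covers by lifting braids to mapping classes of the fiber, a method which is special to surfaces. In higher dimensions, branched covers have mainly served to construct contact manifolds and their fillings \cite{Ge,ON,Gir}. The closest work to ours is that of Avdek \cite{Av} and Casals--Etnyre \cite{CaE}, who describe cyclic covers along the boundary of a Liouville hypersurface as Liouville connected sums. We address the converse problem of presenting a given domain as a cover. For closed symplectic 4-manifolds, Auroux \cite{Au} solved this problem with no bound on the degree.

\subsection{Main results}
The bound of Theorem~\ref{thm:main} improves with the connectivity of $W$ (Thm.~\ref{thm:detailed}). In the following cases it does not depend on the dimension.

\begin{corollary}\label{cor:six}
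Let $n\ge3$. Up to deformation, every contractible Weinstein domain of dimension $2n$ is a simple 6-fold cover of the ball, and the disk cotangent bundle of every homotopy $n$-sphere is a simple 5-fold cover of the ball.
\end{corollary}

This applies, for example, to McLean's infinite families of exotic Weinstein balls \cite{Mc}. If we do not ask for control of the degree or of the ramification, no hypothesis is needed.

\begin{theorem}\label{thm:all}
Every Weinstein domain is deformation equivalent to a cover of the ball.
\end{theorem}

The next result shows that neither the bound nor the hypothesis of Theorem~\ref{thm:main} is an artifact of the proof.

\begin{theorem}\label{thm:lower}
Let $n\ge3$.
\begin{enumerate}
\item A cover of the ball which is homotopy equivalent to $T^*T^n$ has degree at least $n+1$.
\item There is a connected Weinstein domain of dimension $2n$ such that every cover of the ball deformation equivalent to it has degree at least $2^{\lfloor\sqrt{n/2}\rfloor}$.
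\end{enumerate}
\end{theorem}

We do not determine the optimal degree in Theorem~\ref{thm:main}, nor whether the degree in Theorem~\ref{thm:all} can be bounded in terms of $n$ alone.

To prove Theorem~\ref{thm:main}, we join two sheets of a cover along the complexification of an isotropic submanifold of the sphere. We call this \emph{adding a neck} (Sec.~\ref{sec:necks}); it is a holomorphic form of Avdek's sum. With one new sheet it attaches all the handles of a given index, at the price of some unwanted 1-handles. For the critical handles, it requires the attaching link to avoid the ramification locus and to project to the standard Legendrian unlink. We arrange the first condition in Section~\ref{sec:walls}. For the second we use extra sheets to change crossings, an idea which goes back to Montesinos \cite{Mo2}. One sheet pays for any number of simultaneous crossing changes, and Murphy's $h$-principle \cite{Mu} shows that two rounds are enough (Sec.~\ref{sec:crossings}). Only the projection becomes loose along the way; the link upstairs keeps its Legendrian isotopy class. A last sheet cancels the unwanted 1-handles.

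Theorem~\ref{thm:all} is proved separately, by the method of Donaldson \cite{Do} in the form given in \cite{GP}.

\section{Background on Weinstein domains and branched covers}

We refer to \cite{CE} for Weinstein and Stein structures. We write $B_r\subset\C^n$ for the closed ball of radius $r$, $B=B_1$, $\xi$ for the standard contact structure on any sphere $\partial B_r$, and $d^c\phi=-d\phi\circ J$. Spheres of different radii are identified radially. Outside Section~\ref{sec:all} we assume $n\ge3$.

\subsection{Weinstein domains}
Up to deformation, a Weinstein domain is a subcritical domain with $n$-handles attached along a link of parametrized Legendrian spheres. We use the following facts.

\begin{enumerate}
\item[(W1)] Suppose that the symplectic forms of two subcritical Weinstein structures on a compact manifold are joined by a path of nondegenerate 2-forms. Then the structures are joined by a Weinstein homotopy whose path of symplectic forms is homotopic to the given path relative to its ends \cite[Thm.~14.3]{CE}.
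\item[(W2)] A subcritical Weinstein cobordism which is diffeomorphic to a product is homotopic to one without critical points \cite[Cor.~14.2]{CE}.
\item[(W3)] Suppose that the Liouville field of a Weinstein cobordism is tangent to a compact Lagrangian $C$ with $\partial C$ in the negative boundary, and that all critical points lie on $C$ and have the same index there. Then the cobordism is the result of attaching $T^*C$ along $\partial C$ \cite[Sec.~2]{EGL}. If $C$ is a disk, this is a single critical handle.
\end{enumerate}

\subsection{Isotropic submanifolds and Legendrian links}
Links consist of parametrized $(n-1)$-spheres. The \emph{standard unlink} consists of copies of the unknot $\R^n\cap\partial B$ in disjoint Darboux balls.

Let $\Lambda\colon S^{n-1}\to\partial W$ be Legendrian. Sending $T_xS^{n-1}$ to $TW$ by $d\Lambda$, sending $x\in\R^n$ to the Liouville vector, and complexifying gives a trivialization of $\Lambda^*TW$. Comparing it with a complex trivialization $\tau$ of $TW$ gives the \emph{rotation class} in $\pi_{n-1}(U(n))$. This class vanishes if $\tau$ extends over the handle attached along $\Lambda$.

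\begin{enumerate}
\item[(L1)] Let $S$ be a closed stably parallelizable manifold of dimension at most $n-1$. Every map $S\to\partial B$ can be $C^0$-approximated by isotropic immersions. Every isotropic immersion can be $C^\infty$-approximated by isotropic embeddings with real-analytic image \cite[Chs.~6, 7]{CE}.
\item[(L2)] A Legendrian sphere in $\partial B$ with zero rotation class is Legendrian regularly homotopic to the unknot. This is Gromov's $h$-principle \cite[Ch.~7]{CE}.
\item[(L3)] Let two loose links in $\partial B$ be joined by a generic Legendrian regular homotopy. Suppose that the algebraic number of double points vanishes for each pair of components and for each single component (modulo 2 in the latter case, if $n$ is odd). Then the links are Legendrian isotopic.
\end{enumerate}

Here a link is loose if each component is loose in the complement of the others. In (L3), the Whitney trick deforms the regular homotopy to a smooth isotopy (see \cite{Ha} and \cite[Ch.~7]{CE}). The links are therefore formally Legendrian isotopic, and Murphy's theorem \cite{Mu} applies.

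\subsection{Covers of the ball}\label{sec:covers}

\begin{definition}
Let $f$ be a finite holomorphic map from a complex $n$-manifold onto a neighborhood of $B_r$, such that $r$ is a regular value of $|f|$. We call $f\colon V=f^{-1}(B_r)\to B_r$ a \emph{cover of the ball}. The \emph{ramification locus} $R$ is the set of critical points of $f$. A cover of degree $d$ is \emph{simple} if a generic point of $f(R)$ has $d-1$ preimages.
\end{definition}

We allow $V$ to be disconnected. \emph{Adding a sheet} means taking the disjoint union with the identity map of the ball. After each construction we rescale so that $r=1$.

The function $|f|^2$ is plurisubharmonic, and its Levi form degenerates exactly on $\ker df$. Let $\psi_0$ be a function whose Levi form is positive on $\ker df$. A \emph{perturbation} is a function $\psi=\eta\psi_0$ with $\eta>0$ small. Then $|f|^2+\psi$ is strictly plurisubharmonic, with Levi form at least $c\eta$ times a fixed metric. In the resulting K\"ahler metric we have $\|d\psi\|=O(\sqrt\eta)$, while $\|d|f|^2\|$ is bounded below away from the critical points of $|f|^2$. Hence the Liouville field of $\lambda=d^c(|f|^2+\psi)$ points out of $\partial V$. This makes $V$ a Weinstein domain, equivalent to the Stein domain $\{|f|^2+\psi\le r^2\}$. The possible $\psi_0$ form a convex cone, so the deformation class does not depend on $\psi$. It is also unchanged by a small change of $r$.

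The perturbation can be supported in any neighborhood of $R$. We call an isotropic submanifold of $(\partial V\setminus R,f^*\xi)$ \emph{unramified}. It is isotropic for every perturbation supported away from it, so an unramified Legendrian link $\Lambda$ determines a deformation class of pairs $(V,\Lambda)$. Small deformations of $f\circ\Lambda$ lift to $\partial V\setminus R$. In the same way, (L1) applies to maps into $\partial V\setminus R$.

\section{Necks and walls}\label{sec:necks}

\subsection{Adding a neck}
We first extend an isotropic submanifold to a complex hypersurface which touches the ball from outside; compare \cite{BS}.

\begin{lemma}\label{lem:H}
Let $S\subset\partial B$ be a closed real-analytic isotropic submanifold. There is a germ of a smooth complex hypersurface $H\supset S$, tangent to $\xi$ along $S$, such that $\rho=\log|z|$ restricted to $H$ has a Morse--Bott minimum along $S$.
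\end{lemma}

\begin{proof}
The submanifold $S$ is totally real. Let $E_x$ be the Hermitian orthogonal complement of $\C x\oplus\C T_xS$. The inclusion $s\colon S\to\C^n$ and the real-analytic bundle $E\subset S\times\C^n$ extend holomorphically to a complexification of $S$. Let $H$ be the image of a neighborhood of $S$ in the extended bundle under $(\zeta,e)\mapsto s(\zeta)+e$. Its tangent space at $x\in S$ is $\C T_xS\oplus E_x=\xi_x$.

In real local coordinates on $S$ we have $\langle\partial_js,s\rangle=0$. Differentiating gives $\langle\partial_i\partial_js,s\rangle=-\langle\partial_js,\partial_is\rangle$. Similarly $\langle\partial_je,s\rangle=-\langle e,\partial_js\rangle=0$ for each local section $e$ of $E$. Taylor expansion now gives
\[
|s(x+iy)+e|^2=1+2|ds_x(y)|^2+|e|^2+O\big((|y|+|e|)^3\big).\qedhere
\]
\end{proof}

Since $H$ is transverse to the complex lines through the origin, $\rho$ is strictly plurisubharmonic on $H$. Shrink $H$ to $\{\rho<a\}$ for a small $a>0$. Then $(h,u)\mapsto e^uh$ identifies $H\times\{|u|<a\}$ with a neighborhood $N$ of $S$ in $\C^n$.

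Let $f\colon V\to B$ be a cover, and let $S_+,S_-\subset\partial V\setminus R$ be disjoint lifts of $S$. For small $a$ they extend to disjoint lifts $N_\pm$ of $N$. Put
\begin{equation}\label{eq:model}
\widetilde N=H\times\{|w|^2<a\},\qquad f'(h,w)=e^{w^2}h,\qquad\text{so that}\quad \log|f'|=\rho(h)+\Re w^2 .
\end{equation}
Away from the set $\{e^uh: u\in[0,a)\}$, the map $f'\colon\widetilde N\to N$ is a trivial double cover with sheets $\{\pm\Im w>0\}$. For $0<\epsilon\ll a$, that set meets $B_{e^{2\epsilon}}$ in a compact subset of $N$. So over the interior of $B_{e^{2\epsilon}}$ we may replace $N_+\sqcup N_-$ by $\widetilde N$, matching $N_\pm$ with $\{\pm\Im w>0\}$. This produces a cover $f'\colon V'\to B_{e^\epsilon}$ of the same degree as $f$.

\begin{definition}
The cover $f'$ is obtained from $f$ by \emph{adding a neck} along $S_\pm$. The \emph{wall} of the neck is $\Delta=\{(h,w)\in\partial V':w\in[0,\infty)\}$.
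\end{definition}

The new part of the ramification locus is $\{w=0\}$, and $f'$ has the local form of Theorem~\ref{thm:main} along it. It is harmless for $H$ to meet the old branch locus, since the sheets involved are different. Near $\{w=0\}$ we use the perturbation $\psi=\eta\chi(|w|)$. Here $\chi$ is nondecreasing, $\chi(t)-t^2$ is constant near $0$, and $\chi(t)=0$ for $t\ge b$, where $b^2\ll\epsilon$. On $\widetilde N$ we then have
\begin{equation}\label{eq:form}
\lambda=2|f'|^2\,(d^c\rho+d\Im w^2)+\eta|w|\chi'(|w|)\,d\theta,\qquad\theta=\arg w .
\end{equation}

\begin{lemma}\label{lem:neck}
Let $V'$ be obtained from $V$ by adding a neck along $S_\pm$.
\begin{enumerate}
\item The domain $V'$ is obtained from $V$ by attaching Weinstein handles of index at most $\dim S+1$ near $S_\pm$. It has the simple homotopy type of $V$ with $S\times[-1,1]$ attached along $S_\pm$.
\item Suppose that $V=V_0\sqcup B$, that $S_+\subset\partial V_0$, and that $S_-=S\subset\partial B$ is Legendrian isotopic to the standard unlink with $m\ge1$ components. Then $V'$ is deformation equivalent to $V_0$ with critical handles attached along $S_+$ and with $m-1$ additional 1-handles.
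\end{enumerate}
\end{lemma}

\begin{proof}
The covers $f$ and $f'$ agree over $B_{e^{-\epsilon}}$. By \eqref{eq:model}, the only critical points of $|f'|$ with values in $[e^{-\epsilon},e^\epsilon]$ form the Morse--Bott manifold $S\times\{0\}$. It has normal index one, and the descending cylinder $C=S\times i[-\sqrt\epsilon,\sqrt\epsilon]$ ends on the radial translates of $S_\pm$. The same holds for $|f'|^2+\psi$. Perturbing by a Morse function on $S$ proves (1).

In case (2), $C$ has dimension $n$, and $\lambda|_C=0$ by \eqref{eq:form}. So $C$ is Lagrangian and tangent to the Liouville field. We keep this property by choosing a Morse perturbation whose differential vanishes on $J(TC)$. By (W3), the neck attaches a copy of $T^*(S^{n-1}\times[-1,1])$ for each component of $S$.

The pair $(B,S)$ is deformation equivalent to $m$ copies of $(B,\R^n\cap\partial B)$, joined by $m-1$ one-handles away from the unknots. Attach these 1-handles last. Each copy of $B$, together with its copy of $T^*(S^{n-1}\times[-1,1])$, is a cobordism attached to $\partial V_0$. Its Liouville field is tangent to the Lagrangian disk $(\R^n\cap B)\cup(S^{n-1}\times[-1,1])$, which contains all its critical points. By (W3) it is one critical handle, attached along the corresponding component of $S_+$.
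\end{proof}

\begin{remark}\label{rem:partial}
We will once need to add only part of a neck. Let $g$ be a real-analytic Morse function on $S$ with $0$ as a regular value, extended holomorphically to $H$. For $0<\delta\ll\epsilon$, carry out the construction with the hypersurface $\{e^{\delta g(h)}h\}$ in place of $H$, and restrict the result to the unit ball. Now
\[
\log|f'|=\rho(h)+\Re w^2+\delta\Re g(h)
\]
is a Morse perturbation of \eqref{eq:model}. Its critical points correspond to those of $g$, with index raised by one and with values $\delta g+O(\delta^2)$. Hence Lemma~\ref{lem:neck}(1) holds with $S$ replaced by $\{g\le0\}$, and there is one handle for each critical point of $g$ in that set.
\end{remark}

\subsection{Moving off the walls}\label{sec:walls}
Call a cover \emph{tame} if it is built from the ball by adding sheets and necks, where each neck is added away from the walls of the earlier ones. The increments $\epsilon$ are taken to decrease rapidly, so that \eqref{eq:model} and \eqref{eq:form} remain valid near each wall. We write $\Delta$ for the disjoint union of the walls. Its boundary is $R\cap\partial V$.

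\begin{proposition}\label{prop:walls}
Let $f\colon V\to B$ be a tame cover.
\begin{enumerate}
\item There is a complex trivialization $\tau_f$ of $TV$ which is homotopic to $df$ over $\partial V\setminus\Delta$.
\item Every map to $V$ from a closed manifold of dimension at most $n-1$ is homotopic to a map into $\partial V\setminus\Delta$.
\item For every Legendrian link $\Lambda\subset\partial V$, the pair $(V,\Lambda)$ can be deformed so that $\Lambda$ is unramified and disjoint from $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) In the coordinates $(h,w)$ and $(h,u)$, the derivative of $f$ on a neck is $\mathrm{id}_{TH}\oplus2w$. Choose a branch of $\log 2w$ on $\C\setminus[0,\infty)$. Let $\kappa$ be a function which vanishes near $[0,\infty)$ and equals $1$ outside a slightly larger neighborhood. Replace the entry $2w$ by $\exp(\kappa\log2w)$ in each neck.

(2) The wall $\{w\ge0,\ \rho(h)+w^2=\epsilon\}$ is a disk bundle over $S\times\{\sqrt\epsilon\}$, which has dimension at most $n-1$. General position moves the map off the cores of the handles of $V$ and hence into $\partial V$. It then moves the map off $S\times\{\sqrt\epsilon\}$ and hence off the wall.

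(3) We first show that each wall is a Liouville hypersurface. By \eqref{eq:form}, $\lambda$ restricts on the wall to a constant multiple of $\beta=d^c\rho$. Consider the form $e^{-w}\beta$, which is the restriction of another contact form. We have
\[
\big(d(e^{-w}\beta)\big)^{n-1}=e^{-(n-1)w}\big(d\beta^{\,n-1}-(n-1)\,dw\wedge\beta\wedge d\beta^{\,n-2}\big).
\]
The part $\{w>0\}$ of the wall is a graph over $\{\rho<\epsilon\}\subset H$. There the bracket equals $(1-dw(Z))\,d\beta^{\,n-1}$, where $Z=\nabla\rho$ is the Liouville field of $\beta$, and $dw(Z)=-d\rho(Z)/2w\le0$. Along $\{w=0\}$ the first term vanishes and the second does not, because $\beta$ is a contact form on $\{\rho=\epsilon\}$. So $e^{-w}\beta$ is a Liouville form. Its Liouville field $Z/(1-dw(Z))$ points outward along the boundary, and its skeleton is $S\times\{\sqrt\epsilon\}$.

A Liouville hypersurface has a neighborhood contactomorphic to a neighborhood of itself in its contactization. There the backward Liouville flow extends to a contact flow. Thus a contact isotopy shrinks $\Delta$ into any neighborhood of its skeleton. After a small Legendrian isotopy, $\Lambda$ misses the skeleton, since $2(n-1)<2n-1$. Applying the inverse of the shrinking isotopy to $\Lambda$ makes it disjoint from $\Delta$.

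The link may still meet the support of $\psi$. Consider the contact forms $\lambda_t=d^c(|f|^2+t\psi)$ on $\partial V\setminus R$, for $0\le t\le1$. We have $\dot\lambda_t=k\,d\theta$ with $k\ge0$. The Gray vector field $X_t\in\ker\lambda_t$ is defined by $\iota_{X_t}d\lambda_t=-k\,d\theta$ modulo $\lambda_t$. It vanishes where $k=0$, and contracting with $X_t$ gives $d\theta(X_t)=0$. Moreover
\[
d|w|(X_t)\;\lambda_t\wedge d\lambda_t^{\,n-1}=-(n-1)\,k\;\lambda_t\wedge d\lambda_t^{\,n-2}\wedge d|w|\wedge d\theta .
\]
On the support of $\psi$, the form $\lambda_t\wedge d\lambda_t^{\,n-2}\wedge d|w|\wedge d\theta$ is a positive multiple of $\beta\wedge d\beta^{\,n-2}\wedge d|w|\wedge d\theta$, and so it is positive. Therefore, as $t$ decreases from $1$ to $0$, the Gray flow preserves $\arg w$ and does not decrease $|w|$. It exists up to $t=0$ and preserves the complement of $\Delta$. It carries $\Lambda$ to links $\Lambda_t$, Legendrian for $\lambda_t$, and $\Lambda_0$ is unramified.

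Finally, choose a much smaller perturbation $\psi'$ supported away from all the $\Lambda_t$. Pass linearly from $\psi$ to $\psi+\psi'$ keeping $\Lambda$ fixed, and then follow $(t\psi+\psi',\Lambda_t)$. This is the required deformation.
\end{proof}

\section{Crossing moves}\label{sec:crossings}

A \emph{crossing} of a Legendrian immersion is a double point at which the two tangent planes are transverse in $\xi$. It has a Darboux chart, with contact form $dz+\frac12(x\,dy-y\,dx)$ and $x,y\in\R^{n-1}$, in which the branches are $\{x=0,z=0\}$ and $\{y=0,z=0\}$. It can be resolved in two ways, by slightly raising one branch or the other.

\begin{definition}
Two Legendrian links in $\partial B$ differ by a \emph{crossing move} if, up to Legendrian isotopy, they are obtained from one immersion by resolving each of its crossings in opposite ways. There is no bound on the number of crossings.
\end{definition}

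\subsection{Two moves suffice}

\begin{proposition}\label{prop:two}
Let $L\subset\partial B$ be a Legendrian link whose components have zero rotation class, and let $U$ be the standard unlink with the same number of components. There is a link which differs from each of $L$ and $U$ by a crossing move.
\end{proposition}

\begin{proof}
We work with fronts in $\R^{2n-1}=\partial B\setminus\{\mathrm{point}\}$. Suppose that two adjacent sheets of a front are graphs $z_-<z_+$ over a small ball. Let $\varphi\ge0$ be a bump function on the ball whose only critical point with value at least $1$ is a nondegenerate maximum, with value slightly larger than $1$. A \emph{push} replaces the lower sheet by $z_-+t\varphi(z_+-z_-)$, for $0\le t\le1$. This homotopy passes through exactly one crossing. So any collection of pushes with disjoint supports is a crossing move.

A push between the two sheets at a cusp edge is a stabilization. It makes the component loose in the complement of the others, and its crossing has a sign $\sigma$ which depends only on $n$; see \cite{Mu} and \cite[Ch.~7]{CE}.

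Represent the components $U_i$ by the usual two-sheeted fronts, lying in disjoint horizontal slabs over disks $D_i\subset\R^{n-1}$. Since $n-1\ge2$, we can choose the disks so that each pair overlaps in an open set which meets no third disk. Over this set we can make any number of disjoint pushes between $U_i$ and $U_j$. Each can be given either sign. Indeed, a first Reidemeister move on the lower front, supported in a small ball, puts a sheet of the opposite orientation on top.

By (L2), there is a generic Legendrian regular homotopy from $L$ to $U$. Let $I_{ij}$, for $i\le j$, be its algebraic numbers of double points. Form $L'$ from $L$ by stabilizing the $i$th component $a_i$ times. Form $U'$ from $U$ by stabilizing the $i$th component $b_i$ times and making pushes of total sign $-I_{ij}$ between $U_i$ and $U_j$ for all $i<j$. Choose $a_i,b_i\ge1$ so that $I_{ii}+\sigma(b_i-a_i)=0$. Then all the algebraic numbers vanish for the homotopy $L'\to L\to U\to U'$. Both $L'$ and $U'$ are loose, so they are Legendrian isotopic by (L3).
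\end{proof}

\subsection{One move costs one sheet}

\begin{proposition}\label{prop:sheet}
Let $f\colon V\to B$ be a connected cover and $\Lambda\subset\partial V$ an unramified Legendrian link whose projection $L=f\circ\Lambda$ is embedded. Let $L'$ differ from $L$ by a crossing move. After adding one sheet, and a neck along a finite set, we obtain a cover $f'\colon V'\to B$ with an unramified link $\Lambda'$ such that:
\begin{enumerate}
\item $(V',\Lambda')$ is deformation equivalent to $(V,\Lambda)$ with some 1-handles attached away from $\Lambda$;
\item $f'\circ\Lambda'$ is embedded and Legendrian isotopic to $L'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We place a small branch sphere at each crossing, so that the two branches lift to different sheets.

\emph{The model.} By isotopy extension, we may describe the move by a homotopy $L_t$ starting at $L$ and supported in disjoint Darboux charts, one for each crossing. After rescaling, each chart contains $\{|x|^2+|y|^2\le2,\ |z|\le1\}$. The link $L$ meets this set in
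\[
P=\{x=0,\ z=\delta\}\qquad\text{and}\qquad Q=\{y=0,\ z=0\},
\]
where $\delta>0$ is as small as we like. The homotopy fixes $P$. It raises the center of $Q$ to height $2\delta$ by a deformation of size $O(\delta)$ supported in $\{|x|\le1/2\}$.

Fix a small $\kappa\gg\delta$. Let $M$ be the graph of $z=\kappa(2|x|^2-1)$ over the unit ball $D\subset\R^{2n-2}$. Its boundary $\Sigma$ is a contact submanifold disjoint from every $L_t$. The hypersurface $M$ misses $P$, and it meets each $L_t$ transversely in the sphere $Q\cap\{|x|^2=1/2\}$. This sphere bounds a disk $E_t\subset L_t$ which contains the moving part of $Q$.

\emph{Shrinking the model.} Let $p\in L$ be the center of the chart. Choose a small ball $O$ around $p$ which meets $L$ only in $Q$, and over which $f$ has a local inverse passing through $\Lambda$. The dilations $(sx,sy,s^2z)$, for $0\le s\le1$, preserve the plane of $Q$. The images of $M\cup Q$ under them miss $P$, since they satisfy $z\le0$ where $x=0$. Cut off the contact Hamiltonian of the dilations, which vanishes on $Q$. This gives an ambient contact isotopy which preserves $L$ and moves $M\cup E_0$ as close to $p$ as we like. We apply it to $L_t$, $M$ and the coordinates.

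The graphs over $\partial D$ of the functions $(1-s)\kappa(2|x|^2-1)+s\kappa$ are now contact submanifolds of $O\setminus L$. They join $\Sigma$ to the round sphere $\partial D\times\{\kappa\}$. This sphere shrinks, through contact submanifolds of $O\setminus L$, towards the point $q=(0,0,\kappa)$.

\emph{The new cover.} Add a sheet, and add a neck along the set of points $q$. One lift of $q$ is given by the local inverse over $O$, and the other lies in the new sheet. (If there are no crossings, use any one point with an unramified lift off $\Lambda$.) By Lemma~\ref{lem:neck}(1), the pair $(V',\Lambda)$ satisfies (1).

Here $H$ is the complex tangent hyperplane at $q$. In Heisenberg coordinates centered at $q$, its intersection with $\partial B_{e^\epsilon}$ is a round sphere in $\{z=0\}$ whose radius tends to $0$ with $\epsilon$. Any two cooriented Darboux charts at $q$ are isotopic near $q$. So, for small $\epsilon$, a contact isotopy supported in $O\setminus L$ takes $\Sigma$ to this new branch sphere. We apply this isotopy to $L_t$ and $M$ as well.

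\emph{Lifting the homotopy.} Over $O$, the old and new sheets together form the double cover of $O$ branched along $\Sigma=\partial M$. We may use $M$ as the branch cut, keeping the labels ``old'' and ``new'' near $\partial O$. Lift the disks $E_t$ to the new sheet. Lift the rest of $L_t$, which does not move, to the old sheet, following $\Lambda$ outside the balls $O$. This is a smooth lift $\Lambda_t$, since $L_t$ crosses the branch cuts exactly along the spheres $\partial E_t$. It is unramified, since the new sheet is ramified only over the spheres $\Sigma$.

Each double point of $L_t$ has one branch in a disk $E_t$ and the other outside all these disks. Hence every $\Lambda_t$ is embedded. By uniqueness of lifts, the isotopy $\Lambda_t$ starts at $\Lambda$. Its endpoint is the required link $\Lambda'$.
\end{proof}

\section{Proofs of main results}

\subsection{Subcritical domains}

\begin{proposition}\label{prop:sub}
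Let $W_0$ be a connected subcritical Weinstein domain with a complex trivialization $\tau$ of its tangent bundle. Suppose that $W_0$ is simple homotopy equivalent to a finite complex $K$ of dimension at most $n-1$, with one vertex and with cells in $\ell$ different positive dimensions. Then there is a tame cover $f\colon V\to B$ of degree $\ell+1$ and a deformation equivalence from $W_0$, with some 1-handles attached, to $V$. It takes an extension of $\tau$ to a trivialization homotopic to $\tau_f$.
\end{proposition}

\begin{proof}
We construct subcritical tame covers $V_k$, each simple homotopy equivalent to the wedge of the skeleton $K^{(k)}$ with some circles. Start with $V_0=B$. If $K$ has no $k$-cells, put $V_k=V_{k-1}$.

Otherwise, use Proposition~\ref{prop:walls}(2) and (L1) to represent the attaching maps of the $k$-cells by a union $S_+$ of unramified isotropic $(k-1)$-spheres in $\partial V_{k-1}\setminus\Delta$, with embedded real-analytic projection $S$. Add a sheet, and add a neck along $S_+$ and the copy of $S$ in the new sheet. By Lemma~\ref{lem:neck}(1), the result $V_k$ is subcritical, and it has the simple homotopy type of $V_{k-1}$ with a cone attached to $S_+$. This cone consists of the $k$-cells with their centers identified, so it adds the $k$-cells and some circles.

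Put $V=V_{n-1}$. Attach 1-handles to $W_0$ to obtain a domain $W_0'$ with a simple homotopy equivalence $W_0'\to V$, and extend $\tau$. The following is the usual uniqueness argument for thickenings \cite{Wa}. By immersion theory, the equivalence is homotopic to an immersion into the interior of $V$ whose derivative is homotopic to the bundle map $\tau_f^{-1}\tau$. Since $W_0'$ has a spine of dimension at most $n-1$, general position and shrinking make this immersion an embedding. The spines of $W_0'$ and $V$ have codimension at least three, so the complement is an $s$-cobordism. We obtain a diffeomorphism $F\colon W_0'\to V$ and a path of real framings $\tau_t$ from $\tau$ to $F^*\tau_f$.

We may take the two ends of this path to be unitary framings. Pulling back the standard form on $\C^n$ by $\tau_t$ then gives a path of nondegenerate 2-forms between the two symplectic forms. By (W1) it is homotopic to the path underlying a Weinstein homotopy. Lifting this homotopy of paths to framings proves the last assertion.
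\end{proof}

\subsection{Domains with trivial tangent bundle}
We now prove a more precise form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:detailed}
Let $W$ be a connected Weinstein domain of dimension $2n\ge6$ with trivial complex tangent bundle. Suppose that its subcritical part $W_0$ satisfies the hypothesis of Proposition~\ref{prop:sub} with the number $\ell$. Then for every $d\ge\ell+5$, the domain $W$ is deformation equivalent to a simple cover of the ball of degree $d$, with the local form given in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
Let $\Lambda\subset\partial W_0$ be the attaching link of the critical handles, and let $\tau$ be a trivialization of $TW$. The components of $\Lambda$ have zero rotation class with respect to $\tau$. If $\Lambda$ is empty, we skip Steps 2 and 3.

\emph{Step 1.} Apply Proposition~\ref{prop:sub}, attaching the 1-handles away from $\Lambda$, and carry $\Lambda$ to $\partial V$. By Proposition~\ref{prop:walls}(3), we may assume that $\Lambda$ is unramified and disjoint from $\Delta$. After a small isotopy, $L=f\circ\Lambda$ is embedded. The rotation classes of $\Lambda$ vanish with respect to $\tau_f$, which is homotopic to $df$ along $\Lambda$. Hence the rotation classes of $L$ vanish. The degree is now $\ell+1$.

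\emph{Step 2.} By Proposition~\ref{prop:two}, two crossing moves take $L$ to the standard unlink. Apply Proposition~\ref{prop:sheet} twice. The pair $(V,\Lambda)$ changes only by 1-handles, and $\Lambda$ now projects to a link isotopic to the standard unlink. The degree is $\ell+3$.

\emph{Step 3.} Make the projection real-analytic by (L1). Add a sheet, and add a neck along $\Lambda$ and the copy of its projection in the new sheet. By Lemma~\ref{lem:neck}(2), the resulting cover, again called $V$, is deformation equivalent to $W$ with some number $m$ of 1-handles attached. The degree is $\ell+4$.

\emph{Step 4.} Choose loops $\gamma_1,\dots,\gamma_m$ in $\partial V\setminus R$ with a common base point, such that $\gamma_i$ is homotopic to a loop running once over the $i$th of these 1-handles and over none of the others. Let $G$ be a disk with $m$ holes, and let $S$ be its double. Map $S$ to $\partial V\setminus R$ by folding it onto $G$, retracting $G$ to a wedge of $m$ circles, and sending these to the $\gamma_i$. Since $2\le n-1$, (L1) deforms this map to an unramified isotropic embedding with embedded real-analytic projection.

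Choose a real-analytic Morse function $g$ on $S$ such that $\{g\le0\}$ is isotopic to $G$ and contains one minimum, $m$ saddles and no other critical points. Add a sheet, and join it to $V$ by the partial neck of Remark~\ref{rem:partial}. Up to homotopy, this attaches a cone to $G$. It adds a 0-handle, a 1-handle which cancels it, and $m$ two-handles. After handle slides, the 2-handles are attached along loops homotopic to the $\gamma_i$. We have $\pi_1(\partial V)=\pi_1(V)$ and $\dim\partial V\ge5$, so the homotopies can be realized by an isotopy in $\partial V$. Thus the 2-handles smoothly cancel the $m$ one-handles.

The new cover is therefore $W$ together with a subcritical cobordism which is diffeomorphic to a product. By (W2) it is deformation equivalent to $W$. Its degree is at most $\ell+5$. Adding a sheet and a neck along one point raises the degree by one and does not change the deformation class.

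All ramification comes from necks, so it has the stated local form. The components of the branch locus which come from one neck are disjoint. Components which come from different necks are distinct, because they lie at different distances from the origin. So the cover is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:six}]
We can always take $\ell\le n-1$, which gives degree $n+4$. If $W$ is contractible, then $W_0$ is $(n-2)$-connected and has a spine of dimension at most $n-1$. It is therefore simple homotopy equivalent to a wedge of $(n-1)$-spheres, and $\ell\le1$.

Homotopy spheres are stably parallelizable, so their cotangent bundles have trivial complex tangent bundle. For $n\ne4$, a homotopy $n$-sphere has a Morse function with two critical points, so $\ell=0$. For $n=4$, take a Morse function with one maximum. The subcritical part of the cotangent bundle is then contractible, and again $\ell=0$.
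\end{proof}

\subsection{Arbitrary Weinstein domains}\label{sec:all}
Every Weinstein domain is deformation equivalent to a Stein domain \cite[Thm.~1.1]{CE}. So let $W=\{\phi\le0\}$, where $\phi$ is an exhausting strictly plurisubharmonic function on a Stein manifold and $0$ is a regular value. Bishop \cite{Bi} approximated such sets by analytic polyhedra defined by exactly $n$ functions. To preserve the deformation class we need an approximation in the $C^1$ sense.

For large $k$, put $|s|_k=|s|e^{-k\phi/2}$, and let $d_k$ be $\sqrt k$ times the distance of the K\"ahler metric of $\phi$. The letters $c,C$ denote positive constants independent of $k$.

\begin{proposition}\label{prop:donaldson}
For large $k$, there is a holomorphic map $f$ from $\{\phi\le1\}$ to $\C^n$ such that $|f|_k\le C$ everywhere and $|f|_k\ge c$ on $\partial W$.
\end{proposition}

\begin{proof}
We use the peak functions of \cite[Sec.~3]{GP}. Each $p\in\partial W$ is the center of a holomorphic chart $B_2$, almost isometric for $d_k$, in which $\partial W$ is $O(k^{-1/2})$-close to the hyperplane $\Pi=\{\Re z_1=0\}$. There is a holomorphic function $\sigma_p$ with $|\sigma_p|_k\le Ce^{-c\,d_k(p,\cdot)^2}$ on $\{\phi\le1\}$ and $|\sigma_p|_k\ge c$ on the chart.

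We first make a local observation. Let $g\colon B_2\to\C^n$ be holomorphic with $|g|\le C$, and let $\delta$ be small. We claim that there is $v\in\C^n$ with
\begin{equation}\label{eq:local}
|v|\le\delta,\qquad |g+v|\ge\delta\,(\log1/\delta)^{-2n}\quad\text{on }\Pi\cap B_{3/2}.
\end{equation}
On $B_{3/2}$, the map $g$ is within $\delta^2$ of a Taylor polynomial $P$ of degree $O(\log1/\delta)$. Since $\dim\Pi=2n-1$, counting monomials shows that $-P(\Pi)$ lies in a real algebraic hypersurface of degree $e=O((\log1/\delta)^{2n-1})$. By Wongkew's estimate \cite{Wo}, the $(c\delta/e)$-neighborhood of this hypersurface has less volume in $B_\delta$ than $B_\delta$ itself, for a small constant $c$. Any $v\in B_\delta$ outside that neighborhood satisfies \eqref{eq:local}.

Choose a maximal $1$-separated set $\{p_i\}\subset\partial W$ for $d_k$. We take $f=\sum v_i\sigma_{p_i}$ with $v_i\in\C^n$. Any such sum satisfies $|f|_k\le C\max|v_i|$. If all $|v_i|\le1$, then by the Cauchy estimates $|f|_k$ is uniformly Lipschitz for $d_k$ in the charts. Given a large $D$, divide the points into $N\le CD^{2n}$ classes, each of them $D$-separated. Fix small constants $\delta_1$ and $c_0$, and put
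\[
\eta_j=\delta_j(\log1/\delta_j)^{-2n},\qquad\delta_{j+1}=c_0\eta_j .
\]
Let $f_{j-1}$ be the sum over the first $j-1$ classes. For $p_i$ in the $j$th class, choose $v_i$ by \eqref{eq:local} with $g=f_{j-1}/\sigma_{p_i}$ and $\delta=\delta_j$. On the part of $\partial W$ within distance one of $p_i$, the final sum satisfies
\[
|f|_k\ge c\eta_j-C\delta_je^{-cD^2}-Cc_0\eta_j-Ck^{-1/2}.
\]
The three errors come from the other points of the $j$th class, from the later classes, and from replacing $\Pi$ by $\partial W$. The constants do not depend on $c_0$ or $D$. We choose $c_0$ to make the second error at most $c\eta_j/4$. The recursion gives $\log1/\delta_N=O(N\log N)$, which is polynomial in $D$. So the first error is at most $c\eta_j/4$ for all $j$ once $D$ is large. The third is at most $c\eta_N/4$ once $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $f$ from Proposition~\ref{prop:donaldson}. By the Lipschitz bound, $|f|_k$ is bounded below on a collar $\{|\phi|\le ck^{-1/2}\}$. In the unscaled metric we have, on this collar,
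\[
\log|f|^2=k\phi+u,\qquad|u|\le C,\qquad|du|\le C\sqrt k .
\]
For large $k$, it follows that $|f|>2$ on the outer boundary of the collar. The upper bound on $|f|_k$ gives $|f|<1$ on $\{\phi\le-ck^{-1/2}\}$. So the restriction of $f$ to $\{\phi<ck^{-1/2}\}$ is proper over the interior of $B_2$. Its fibers there are compact analytic subsets of a Stein manifold, and hence finite.

For $0\le t\le1$, the function $k\phi+tu=(1-t)k\phi+t\log|f|^2$ increases along $\nabla\phi$ in the collar and changes sign there. Its zero sets bound a smooth family of domains $V_t$, where $V_0=W$ and $V_1$ is a cover of the unit ball. For $t<1$ these domains are strictly pseudoconvex. For $t$ close to $1$, the domain $V_t$ is defined near its boundary by $|f|^2e^{\eta\phi}\le1$ with $\eta$ small, which is a perturbation as in Section~\ref{sec:covers}. Thus $W$ is deformation equivalent to $V_1$.
\end{proof}

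\section{Lower bounds for the degree}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(1) We adapt the cup length argument of Berstein and Edmonds \cite{BE}. Let $f\colon V\to B$ have degree $d$. The map $V\to\Sym^dV$ which sends $v$ to the fiber through $v$, with multiplicities, factors through $B$. So it is null-homotopic. It also factors through a map $V\to V\times\Sym^{d-1}V$ whose first component is the identity.

Let $x_1,\dots,x_n$ be a basis of $H^1(V;\mathbb Q)$. Adjoin odd variables $\theta_1,\dots,\theta_n$ to the coefficients, and put $x=\sum\theta_ix_i$. This element is even, and $x^n\ne0$. Let $x_{(j)}$ be its pullback to $V^d$ from the $j$th factor. The identity $\prod_{j=1}^d(x_{(1)}-x_{(j)})=0$ reads
\[
x_{(1)}^d=e_1x_{(1)}^{d-1}-e_2x_{(1)}^{d-2}+\dots\pm e_d,
\]
where the $e_j$ are the elementary symmetric functions of $x_{(1)},\dots,x_{(d)}$. The rational cohomology of a finite quotient is the invariant part of the cohomology. So the identity holds on $V\times\Sym^{d-1}V$, and the $e_j$ come from classes of positive degree on $\Sym^dV$. Pulling back to $V$ gives $x^d=0$. Hence $d\ge n+1$.

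(2) Put $r=\lfloor\sqrt{n/2}\rfloor$. Let $G$ be the Grassmannian of $r$-planes in $\C^{2r}$, with tautological bundle $E$ and quotient bundle $Q$. Its real dimension is $2r^2\le n$. So there is a real vector bundle $\nu$ over $G$ with $TG\oplus\nu\cong E\oplus\C^{n-r}$. The disk bundle of $\nu$ is almost complex and has handles of index at most $n$. By Eliashberg's existence theorem \cite[Ch.~13]{CE}, it has a Weinstein structure in this almost complex class.

Let $f\colon V\to B$ be a cover in its deformation class. The Thom--Porteous class of the locus where $\dim\ker df\ge r$ is
\[
\det\big(c_{r+j-i}(-TV)\big)_{1\le i,j\le r}=c_r(Q)^r,
\]
which is the class of a point of $G$ \cite[Ch.~14]{Fu}. So the locus is nonempty. At one of its points, after an affine change of coordinates in $\C^n$, all components of $f$ vanish and $r$ of them vanish to second order. The local multiplicity of $f$ at this point is at least $2^r$, and therefore so is its degree.
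\end{proof}

\section{Questions and future directions}

\subsection{The optimal degree}
In the proof of Theorem~\ref{thm:main}, the handles account for $n+1$ sheets, which is the lower bound of Theorem~\ref{thm:lower}(1). Two further sheets change crossings, and one cancels 1-handles. For $n=2$ the lower bound is attained \cite{LP}.

\begin{question}
Does Theorem~\ref{thm:main} hold with degree $n+1$? What is the least degree which suffices for all contractible Weinstein domains?
\end{question}

\subsection{Nontrivial tangent bundles}
Tame covers have trivial tangent bundle, and the proof of Theorem~\ref{thm:lower}(2) shows that Chern classes can force ramification of high corank. A bound for all Weinstein domains would therefore need local models other than necks.

\begin{question}
Is there a function $d(n)$ such that every connected Weinstein domain of dimension $2n\ge6$ is deformation equivalent to a cover of the ball of degree at most $d(n)$?
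\end{question}

\end{document}
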